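\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cl}{\mathcal L}
\newcommand{\ck}{\mathcal K}
\newcommand{\ca}{\mathcal A}
\newcommand{\cs}{\mathcal S}
\newcommand{\cu}{\mathcal U}
\newcommand{\h}{\mathfrak h}
\newcommand{\B}{\mathfrak B}
\newcommand{\e}{\varepsilon}
\newcommand{\bz}{\mathbf z}
\newcommand{\dist}{\operatorname{dist}}

\title{A Cameron--Martin theorem in time for the KPZ fixed point}
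\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which deterministic functions can be added to the height $t\mapsto\h_t(0)$ of the KPZ fixed point without changing its null sets. For general initial data and any compact interval of positive times, the laws of $\h_t(0)+f(t)$ and $\h_t(0)$ are equivalent if $f$ lies in the Sobolev space $H^{5/6}$, and singular otherwise. In the stationary case we prove an integration by parts formula whose Fisher information is exactly a multiple of the squared homogeneous $H^{5/6}$ norm. For $f\in H^1$, equivalence persists when the height is observed at any compact set of sites of box dimension less than $1/2$. It fails for every non-constant $f$ once an interval of sites is observed.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
The KPZ fixed point, constructed in \cite{MQR}, is the conjectured scaling limit of one-dimensional interfaces in the Kardar--Parisi--Zhang class. Following \cite{NQR}, we define it through the directed landscape of \cite{DOV}.

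\begin{definition}[Directed landscape]
The directed landscape is the random continuous function $\cl(x,s;y,t)$, $s<t$, which satisfies
\[
\cl(x,r;y,t)=\max_z\{\cl(x,r;z,s)+\cl(z,s;y,t)\},\qquad r<s<t,
\]
is independent on disjoint time intervals, and for which $\cl(x,s;y,s+\tau)$ has the law of $\tau^{1/3}\cs(\tau^{-2/3}x,\tau^{-2/3}y)$ as a function of $(x,y)$. Here $\cs$ is the Airy sheet.
\end{definition}

\begin{definition}[KPZ fixed point]
Fix $0<a<b$. Let $\h_0:\R\to[-\infty,\infty)$ be upper semicontinuous, not identically $-\infty$, possibly random but independent of $\cl$, and such that
\begin{equation}\label{growth}
\limsup_{|x|\to\infty}\h_0(x)/x^2<1/b .
\end{equation}
For $0<t\le b$ put $\h_t(x)=\sup_y\{\h_0(y)+\cl(y,0;x,t)\}$.
\end{definition}

This class includes narrow wedge, flat and Brownian data.

In the space variable, the null sets of the KPZ fixed point are understood: on compact intervals its increments have the same null sets as Brownian motion \cite{CH,SV,TS}. Much less is known in the time variable, where the increments are not Gaussian at any scale. Das, Ghosal and Lin \cite{DGL} found their exact size at a fixed time,
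\begin{equation}\label{lil}
\limsup_{\e\downarrow0}\frac{\h_{1+\e}(0)-\h_1(0)}{\e^{1/3}(\log\log\e^{-1})^{2/3}}=\Big(\frac32\Big)^{2/3}\quad\text{a.s.}
\end{equation}
This is one almost sure property, and it detects some deterministic perturbations of the path. We ask which perturbations are detected by no almost sure property at all. For Brownian motion, the answer is the Cameron--Martin theorem.

\subsection{Main results}
For a nonempty compact $F\subset\R$ and $f\in C[a,b]$, let $\mu^F_f$ be the law on $C(F\times[a,b])$ of $(x,t)\mapsto\h_t(x)+f(t)$, and write $\mu^F=\mu^F_0$. The space $H^{5/6}[a,b]$ consists of the restrictions of functions in $H^{5/6}(\R)$. Equivalently, it is the set of $f\in C[a,b]$ with
\[
\int_a^b\!\!\int_a^b\frac{|f(t)-f(s)|^2}{|t-s|^{8/3}}\,ds\,dt<\infty .
\]

\begin{theorem}[Cameron--Martin theorem in time]\label{t:one}
Let $f\in C[a,b]$. If $f\in H^{5/6}[a,b]$, then $\mu_f^{\{0\}}$ and $\mu^{\{0\}}$ are mutually absolutely continuous. Otherwise they are mutually singular.
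\end{theorem}

\noindent$\bullet$ \emph{Why is the exponent $5/6$?}
On a time interval $I$ the height fluctuates by $|I|^{1/3}$. Suppose that each dyadic interval carried an independent variable of this size with a smooth density. Moving it by the increment $\Delta_If$ would cost $(\Delta_If)^2|I|^{-2/3}$, and the sum of these costs is comparable to the squared $H^{5/6}$ seminorm. The same exponent governs fractional Brownian motion of index $1/3$ \cite{Pic}.

The criterion is much finer than \eqref{lil}. A shift that behaves like $|t-1|^{1/3}\big|\log|t-1|\big|^{-\beta}$ near $t=1$, and is smooth elsewhere, is detectable exactly when $\beta\le1/2$.

\smallskip
\noindent$\bullet$ \emph{Can the shift be absorbed into the driving noise?}
For the KPZ equation, a result of this kind would come from Girsanov's theorem for white noise. Part (b) below rules out that route for the fixed point.

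\begin{theorem}[Many sites]\label{t:many}
Let $F\subset\R$ be nonempty and compact.
\begin{enumerate}[label=(\alph*),leftmargin=20pt]
\item If $F$ has upper box dimension less than $1/2$, then $\mu^F_f$ and $\mu^F$ are mutually absolutely continuous for every $f\in H^1[a,b]$.
\item If $F$ has nonempty interior, then $\mu_f^F$ and $\mu^F$ are mutually singular for every non-constant $f\in C[a,b]$.
\end{enumerate}
\end{theorem}

Take $f(t)=vt$. An unknown growth velocity $v$ is determined by the interface in any open space-time window. It is not determined by a continuous record, over $[a,b]$, of the heights at finitely many sites, or even at a thin Cantor set of sites.

In the stationary case we obtain an identity. Let $X(t)$, $t\in\R$, be the height at $0$ of the stationary KPZ fixed point, normalized by $X(0)=0$ (see Section \ref{s:stat}).

\begin{theorem}[Integration by parts in time]\label{t:ibp}
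There is a constant $\mathfrak c\in(0,\infty)$ with the following property. For each $f\in H^{5/6}(\R)$ there is a unique square integrable function $\rho_f$ of $X$ such that
\[
\sum_{i=1}^k(f(t_i)-f(0))\,\E\,\partial_i\Phi(X(t_1),\dots,X(t_k))=\E\big[\Phi(X(t_1),\dots,X(t_k))\,\rho_f\big]
\]
for all $k$, all $t_1,\dots,t_k$ and all $\Phi\in C_b^1(\R^k)$. Moreover,
\[
\E\rho_f^2=\mathfrak c\int_\R|\xi|^{5/3}|\hat f(\xi)|^2\,d\xi .
\]
\end{theorem}

We do not compute $\mathfrak c$. Here are two sample consequences of Theorem \ref{t:one}.

\begin{corollary}\label{cor}
(a) Let $a<a'<b'<b$. Given $\h_t(0)$ for $t\in[a,b]\setminus(a',b')$, the conditional law of the path on $[a',b']$ almost surely has full support among continuous functions with the given end values.

(b) For every $g\in C[a,b]$, the maximum of $\h_t(0)-g(t)$ over $[a,b]$ has a law equivalent to Lebesgue measure, and is almost surely attained only once.
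\end{corollary}

Theorem \ref{t:many} leaves a gap. If $F$ has dimension $d$, then $F\times[a,b]$ meets about $\ell^{-1-2d/3}$ boxes of duration $\ell$ and width $\ell^{2/3}$. A unit drift costs $\ell^{4/3}$ in each. The total diverges for $d>1/2$, which suggests that part (a) is sharp.

\begin{conjecture}
Theorem \ref{t:many}(b) holds whenever $F$ has Hausdorff dimension greater than $1/2$.
\end{conjecture}

\subsection{Proof ideas}
We construct the independent variables of the heuristic above.

First, on a window of any size, the Airy sheet contains an independent additive constant with a smooth density, outside an event of very small probability. The size of this constant decays only polynomially in the size of the window.

Second, long geodesics are sparse. At each dyadic scale we find short vertical \emph{walls} near $F$ that no relevant geodesic touches. They cut a neighbourhood of the observed region into cells, like a Whitney decomposition. Across each cell we place a thin horizontal \emph{gate}, inside which we replace the landscape by an independent copy. This gives one free constant per cell. For any path that avoids the walls, the time intervals of the visited cells tile its lifetime. So if we raise the constant of each cell by the increment of $f$ over its time interval, every observed height at time $t$ rises by exactly $f(t)$. This holds even though the maximizing path may change.

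The construction loses logarithmic factors and handles only $f\in H^1$. An interpolation argument removes the logarithms and shows that the stationary process has finite Fisher information. This information is a quadratic form in $f$, invariant under translation and scaling, which identifies it as the $H^{5/6}$ form. Finally, independence of time slabs takes us from infinitesimal shifts to finite ones.

\subsection{Literature review}
Brownian absolute continuity in space was proved for the Airy line ensemble in \cite{CH} and for general initial data in \cite{SV}. A bounded density for the former was obtained in \cite{Dau}, and mutual absolute continuity for the latter in \cite{TS}. An integration by parts formula for the spatial derivative of the height appears in \cite{GQX}. In the time direction there are multi-time formulas \cite{JR,Liu}, a study of correlations \cite{FS}, and the laws of the iterated logarithm of \cite{DGL}. We know of no earlier quasi-invariance theorem for the temporal process.

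The directed landscape is a black noise \cite{HP,GGH}, and \cite{Det} shows that it is determined by the KPZ fixed point. Theorem \ref{t:many}(b) is in the same spirit, and is included mainly for contrast.

Several of our tools come from earlier work. Resampling the top lines of the Airy line ensemble to study the sheet follows \cite{SV,TS}. Couplings like Lemma \ref{l:patch} appear in \cite{Dau2}, and spatial independence of the landscape is also treated in \cite{GGH}. The comparison of increments in Lemma \ref{l:avoid} is of the type used in \cite{Pim}, and \cite{DGL} replaces whole time slabs of the landscape to gain independence. Splitting a smooth component off a law is classical (see \cite{BC}), as is differentiation of measures along a vector (see \cite{Bog}).

\subsection*{Outline}
Section \ref{s:tools} collects known results and two lemmas on geodesics. Section \ref{s:sheet} finds the free constant in the Airy sheet. Section \ref{s:rep} builds the walls and gates. Section \ref{s:proofs} proves the main results. Two analytic lemmas are in Appendix \ref{app}.

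\section{Basic framework and tools}\label{s:tools}

Constants $C$ may change from line to line. We write $\B$ for two-sided Brownian motion of variance $2$. The norm $\|\cdot\|$ of a signed measure is its total variation.

\subsection{Facts about the directed landscape}
The following can be found in \cite{DOV}. The law of $\cl$ is invariant under translations and under $1{:}2{:}3$ scaling. Both $\cl(0,0;\cdot,1)$ and $\cl(\cdot,0;0,1)$ have the law of the parabolic Airy process $\ca_1$, and $\ca_1(y)+y^2$ is stationary. The quadrangle inequality states that
\begin{equation}\label{quad}
\cl(x,s;y',t)+\cl(x',s;y,t)\le\cl(x,s;y,t)+\cl(x',s;y',t),\qquad x\le x',\ y\le y'.
\end{equation}
The length $|\pi|_\cl$ of a continuous path $\pi:[s,t]\to\R$ is the infimum of $\sum_i\cl(\pi(t_{i-1}),t_{i-1};\pi(t_i),t_i)$ over partitions of $[s,t]$. It is additive under concatenation. A geodesic is a path of length $\cl(\pi(s),s;\pi(t),t)$. Almost surely every pair of points is joined by a geodesic, and for a fixed pair it is almost surely unique.

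For a pair $u=(x,s;y,t)$ put $\tau=t-s$ and $\ck(u)=\cl(u)+(x-y)^2/\tau$. Call $\cl$ \emph{$S$-regular} if for all $u$,
\begin{equation}\label{reg}
|\ck(u)|\le S\tau^{1/3}\log^2(4+|u|+\tau^{-1}).
\end{equation}
By \cite[Corollary 10.7]{DOV}, this fails with probability at most $Ce^{-S^{3/2}/C}$.

We also use three facts about spatial profiles.
\begin{enumerate}[label=(B\arabic*),leftmargin=30pt]
\item\label{B1} If $\h_0=\B$, then $\h_t-\h_t(0)$ has the law of $\B$ \cite[Theorem 4.5]{MQR}.
\item\label{B2} The law of $\ca_1-\ca_1(0)$ on $[0,1]$ has a bounded density with respect to that of $\B$ \cite{Dau}.
\item\label{B3} Under \eqref{growth}, for $0<t\le b$ the law of $\h_t-\h_t(0)$ on any compact interval is absolutely continuous with respect to that of $\B$ \cite[Theorem 1.2]{SV}.
\end{enumerate}

\subsection{Straightness of geodesics and patching}
Put
\[
\omega(\tau)=\omega_S(\tau)=S^{1/2}\tau^{2/3}(S+|\log\tau|).
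\]
For large $S$ the function $\omega$ is increasing, while $\omega(\tau)/\tau$ is decreasing and grows by a factor of at least $1.1$ when $\tau$ is halved.

\begin{lemma}\label{l:straight}
Let $S$ be large and $\cl$ be $S$-regular. Let $\gamma$ be a geodesic on $[s,t]$, with $\tau=t-s$, passing through a point $(x_0,t_0)$ of norm at most $e^{2S}$.
\begin{enumerate}[label=(\alph*),leftmargin=20pt]
\item If $|\gamma(t)-\gamma(s)|\le e^{3S}(1+\tau)$, then $\gamma$ stays within $C\omega(\tau)$ of its chord.
\item If $|\gamma(t)-\gamma(s)|\le\omega(\tau)$, then $|\gamma(t')-x_0|\le C\omega(|t'-t_0|)$ for all $t'\in[s,t]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $D=\tau^{2/3}w$ be the largest horizontal distance to the chord, and split $\gamma$ where it is attained. The parabolic terms lose at least $4D^2/\tau$, which must be made up by three values of $\ck$. All points of $\gamma$ have norm at most $2D+e^{4S}(1+\tau)$. Hence \eqref{reg} gives $w\le CS^{1/2}(S+|\log\tau|+\log(1+w))$, and so $w\le CS^{1/2}(S+|\log\tau|)$.

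(b) Choose intervals $[s,t]=H_0\supset\dots\supset H_k$, where $H_k$ has endpoints $t_0,t'$. Let each have half the length of the previous one, except that $H_k$ may have more than half. Let $v_i$ be the slope of the chord over $H_i$. If (a) applies on $H_i$, then $|v_{i+1}-v_i|\le C\omega(|H_i|)/|H_i|$. These bounds grow geometrically. By induction, $|v_i|\le C'\omega(|H_i|)/|H_i|$ with $C'$ absolute, and for large $S$ this keeps (a) applicable. Take $i=k$.
\end{proof}

A \emph{pattern} is a map $\Pi$ from the space-time plane to a finite set of labels. It prescribes which independent source of noise is used at each point.

\begin{lemma}\label{l:patch}
Given finitely many patterns, there is a coupling of directed landscapes $\cl^\Pi$ with these properties.
\begin{enumerate}[label=(\alph*),leftmargin=20pt]
\item Almost surely, if $\Pi=\Pi'$ on $U\times(t_1,t_2)$ with $U$ an open interval, then every path in $U\times[t_1,t_2]$ has the same length in $\cl^\Pi$ and in $\cl^{\Pi'}$.
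\item Families of patterns that use disjoint sets of labels give independent families of landscapes.
\item The law of the pair $(\cl^\Pi,\cl^{\Pi'})$ depends only on the set $\{\Pi=\Pi'\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorems 1.7 and 1.8]{DV}, rescaled exponential last passage percolation converges in law to $\cl$, uniformly on compact sets. The geodesics between rational pairs converge jointly with it in the Hausdorff metric.

Take an independent array of weights for each label. In the array for $\Pi$, use at each site the weight whose label is the value of $\Pi$ at the rescaled site. Pass to a joint subsequential limit, realized almost surely. Properties (b) and (c) hold before the limit, and so also in the limit.

For (a), let $u$ be a rational pair whose $\cl^\Pi$-geodesic lies in the open set $U\times(t_1,t_2)$. The approximating geodesics eventually lie there too, so $\cl^\Pi(u)\le\cl^{\Pi'}(u)$. The symmetric statement also holds. Let $U'\subset U$ be a compact interval. By Lemma \ref{l:straight}(a), both statements apply to all rational pairs in $U'\times(t_1,t_2)$ of small enough duration. By continuity, $\cl^\Pi=\cl^{\Pi'}$ for all pairs in $U'\times[t_1,t_2]$ of small enough duration. Lengths can be computed along fine partitions, so (a) follows.
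\end{proof}

\subsection{Last passage across the melon}
For functions $g_1,g_2,\dots$, $s\le t$ and $k\ge m$, put
\[
g[(s,k)\to(t,m)]=\max_{s=t_k\le\dots\le t_{m-1}=t}\ \sum_{i=m}^k\big(g_i(t_{i-1})-g_i(t_i)\big).
\]
Let $w_1>\dots>w_n$ be nonintersecting standard Brownian motions started at $0$. For $x\ge0$ set $x_n=x-n^{1/3}/2$ and
\[
\ca^n_i(y)=n^{1/6}\big(w_i(1+2yn^{-1/3})-2\sqrt n-2yn^{1/6}\big),\qquad
\cs^n(x,y)=\ca^n[(x_n,n)\to(y,1)]-n^{2/3}.
\]
\begin{enumerate}[label=(M\arabic*),leftmargin=32pt]
\item\label{M1} Uniformly on compact sets, $\cs^n$ converges in law to $\cs$, and $\ca^n$ to the parabolic Airy line ensemble $\ca$ \cite[Theorem 1.3, Proposition 4.1]{DOV}, \cite{CH}. The ensemble $\ca(y)+y^2$ is stationary and reflection invariant. Also $k^{-2/3}\ca_k(0)\to-(3\pi/2)^{2/3}\in(-3,-1)$ in probability \cite{Sos}.
\item\label{M2} Given the rest of $\ca^n$, its top $k$ lines on an interval are independent Brownian bridges of variance $2$, conditioned to keep the ensemble ordered \cite{CH}.
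\item\label{M3} $\ca^n[(x_n,n)\to(y,k)]-n^{2/3}-\ca^n_k(y)$ has the law of the maximum of $\sum_{i\le k}(\ca_i^n(t_{i-1})-\ca^n_i(t_i))$ over $y-x=t_0\le\dots\le t_k=y$ \cite[Lemma 5.3]{DOV}.
\item\label{M4} The numbers $q_k=\P(\ca[(0,k)\to(1,1)]>3\sqrt k)$ are summable \cite[Theorem 6.3]{DOV}.
\end{enumerate}

\section{A free constant in the Airy sheet}\label{s:sheet}

Throughout, $\zeta$ denotes a sum of ten independent uniform variables on $[0,1]$.

\begin{proposition}\label{p:sheet}
Let $M$ be a large integer and $V$ an interval of length at most $M$. One can couple $\cs$ with a random continuous function $\cs'$, and a copy of $\zeta$ independent of $\cs'$, so that
\[
\P\big(\cs=\cs'+M^{-91/3}\zeta\ \text{ on }V^2\big)\ge1-e^{-\sqrt M}.
\]
\end{proposition}

We first split off one uniform variable with fixed positive probability.

\begin{lemma}\label{l:unif}
For each large integer $R$, the law of $\cs|_{[1,R]^2}$ dominates $\frac1{20}$ times the law of $Y+R^{-15}U$, for some random continuous function $Y$ and an independent uniform variable $U$ on $[0,1]$.
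\end{lemma}

\begin{proof}
It suffices to prove this for $\cs^n$ with $n$ large. Indeed, the functions $Y$ are then tight, and domination passes to a subsequential limit. In this proof, ``likely'' means with probability tending to $1$ as first $n\to\infty$ and then $R\to\infty$. By \ref{M4}, choose $K\in[R^7,2R^7]$ with $q_K\le CR^{-7}$.

\smallskip\noindent\textbf{Step 1.} Let $\mathsf E$ be the event that for all $x,y\in[1,R]$, some maximizing path for $\cs^n(x,y)$ uses only the top $K$ lines after time $0$. We show that $\mathsf E$ is likely. Maximizing paths are ordered in their endpoints, so it suffices to treat $x=y=R$.

Consider a path for $\cs^n(R,R)$ that is on line $K$ at some time $t\in[0,R]$. Extend its first part along line $K$ up to time $R$, and its second part along line $K$ back to time $0$. This shows that its value is at most
\begin{equation}\label{deep}
\big(\ca^n[(R_n,n)\to(R,K)]-n^{2/3}-\ca^n_K(R)\big)+\ca^n_K(0)+\ca^n[(0,K)\to(R,1)].
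\end{equation}
The last term converges in law to $P=\ca[(0,K)\to(R,1)]$. By \ref{M3} and \ref{M1}, the first converges in law to $P+2R^2$. Since $P\le\sum_{i=0}^{R-1}\ca[(i,K)\to(i+1,1)]$, we have $\P(P>3R\sqrt K)\le Rq_K$. So it is likely that \eqref{deep} is at most $7R\sqrt K-K^{2/3}<-R$. It is also likely that $\cs^n(R,R)>-R$, and then no such path is maximizing.

\smallskip\noindent\textbf{Step 2.} Let $\phi$ be $1$ on $[1,R]$, $0$ outside $(0,R+1)$, and linear in between. Put
\[
Z=\frac1{2K}\sum_{i\le K}\big(\ca^n_i(1)-\ca^n_i(0)+\ca^n_i(R)-\ca^n_i(R+1)\big).
\]
By \ref{M1}, $|Z|\le K$ is likely. Let $\mathcal F$ be generated by $\ca^n_i-Z\phi$ for $i\le K$ and by $\ca^n_i$ for $i>K$. For unconditioned bridges on $[0,R+1]$, the variable $Z$ is $N(0,1/K)$. Its covariance with each bridge is $\phi/K$, so it is independent of the bridges minus $Z\phi$. By \ref{M2}, given $\mathcal F$ the law of $Z$ is therefore $N(0,1/K)$ conditioned on an upper half-line.

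Fix $\mathcal F$ and vary $Z$. The value of a path ending at $y\in[1,R]$ is affine in $Z$, with slope $1-\phi(t)\le1$, where $t$ is the time at which it enters the top $K$ lines. The slope is $1$ if $t\le0$. Hence $\mathsf E$ also corresponds to an upper half-line of values of $Z$, possibly empty. On $\mathsf E$ we have $\cs^n=T+Z$ on $[1,R]^2$, with $T$ measurable with respect to $\mathcal F$.

Thus on $\mathsf E$ the conditional density of $Z$ is proportional to $e^{-Kz^2/2}$ on a half-line $(\beta,\infty)$. Cut this half-line into intervals of length $R^{-15}\le K^{-2}$. On each interval that meets $[-K,K]$, the density varies by a factor of at most $e^2$. So it dominates a mixture of uniform laws on these intervals, of expected total mass at least $e^{-2}\P(\mathsf E,|Z|\le K)\ge1/20$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sheet}]
We may take $V=[0,M]$ and $\cs=\cl(\cdot,0;\cdot,1)$. Let $V'=[-M,2M]$ and $\cs_i=\cl(\cdot,\frac{i-1}M;\cdot,\frac iM)$. Apply Lemma \ref{l:unif} with $R=M^2$, after translation and scaling. On $V'^2$ we can then write
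\[
\cs_i=Y_i+M^{-91/3}\epsilon_iU_i,\qquad1\le i\le M.
\]
Here the pairs $(Y_i,\epsilon_i)$ and the uniform variables $U_i$ are all independent, and $\epsilon_i$ is Bernoulli$(1/20)$.

If $\cl$ is $\sqrt M$-regular, then by Lemma \ref{l:straight}(a) the sheet on $V^2$ is the metric composition of the $\cs_i$ with intermediate points in $V'$. Additive constants pass through this composition. Let $\zeta$ be the sum of the $U_i$ over the first ten indices with $\epsilon_i=1$, and let $\cs'$ be the composition with these ten terms removed. If there are fewer than ten such indices, take $\cs'=0$ and $\zeta=U_1+\dots+U_{10}$. The failure probability is at most $Ce^{-M^{3/4}/C}$.
\end{proof}

\section{Landscape replacement between walls}\label{s:rep}

Fix $d\in(0,1/2)$. Constants in this section depend only on $d$. The data are:
\begin{itemize}[leftmargin=20pt]
\item a large integer $S$, integers $1\le L,W\le e^S$, and $R_0=S^{27}$;
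\item a set $F\subset[-W,W]$ that can be covered by $W\e^{-d}$ intervals of length $\e$, for each $\e\in(0,1]$;
\item an absolutely continuous $f:\R\to\R$ with $f'\in L^2$ supported in $[0,L]$;
\item a countable family $\cu$ of pairs $u=(x,s;y,t)$.
\end{itemize}
Every $u\in\cu$ must satisfy:
\begin{enumerate}[label=(A\arabic*),leftmargin=30pt]
\item\label{A1} an endpoint with time in $(-2R_0,L+2R_0)$ has position in $F$ and dyadic rational time;
\item\label{A2} either $t<0$ or $|x-y|\le\omega_S(t-s)$.
\end{enumerate}
Finally, we assume one of the following:
\begin{enumerate}[label=(\Roman*),leftmargin=30pt]
\item $L=1$ and $f(0)=f(1)$;
\item $W\ge S^2(L+4R_0)$, and all endpoints lie in $[-W,W]\times[-2R_0,L+2R_0]$.
\end{enumerate}

\begin{proposition}\label{p:main}
For a Borel set $E\subset\R^\cu$ let
\[
G(\theta)=\P\Big(\big(\cl(u)+\theta(f(t)-f(s))\big)_{u\in\cu}\in E\Big).
\]
With $D=S^CW^{1/2}\|f'\|_2$, we have for all $\theta\in\R$
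\begin{align}
|G(\theta)^{1/8}-G(0)^{1/8}|&\le D|\theta|+2e^{-S/8},\label{first}\\
|G(2\theta)-2G(\theta)+G(0)|&\le D^2\theta^2+4e^{-S}.\label{second}
\end{align}
\end{proposition}

Approximating $E$ by cylinder sets, we may assume that $\cu$ is finite. We then replace $F$ by the finite set of its points that occur in $\cu$, together with $\Z\cap[-2W,2W]$. The new set can be covered by $6W\e^{-d}$ intervals of length $\e$.

\subsection{Walls, boxes and gates}
For $j\ge0$ put
\[
\ell_j=2^{-j},\qquad p_j=S+j,\qquad r_j=p_j^{21}\ell_j^{2/3},\qquad F_j=\{x:\dist(x,F)<r_j\}.
\]
For large $S$ we have $0.62\le r_{j+1}/r_j\le0.64$. The set $F_0$ is an interval, and $F_j$ has at most $6W\ell_j^{-2d/3}$ components. Choose $n\ge1$ so large that each component of $F_n$ contains just one point of $F$, and all endpoint times in $[0,L]$ are multiples of $\ell_n$.

An \emph{interval of level $j$}, for $0\le j\le n$, is a time interval $I=[i\ell_j,(i+1)\ell_j]\subset[0,L]$ with $i\in\Z$. Let $J_I$ be its initial segment of length $p_j^{-90}\ell_j$.

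Let $I$ have level $j$, and let $e$ be an endpoint of a component of $F_j$. The \emph{candidates} for $(I,e)$ are the points of that component at distance $kp_j^{10}\ell_j^{2/3}$ from $e$, for $1\le k\le p_j^2$. A \emph{selection} $\bz$ picks one candidate $z$ for every $(I,e)$. It determines the following objects.

\begin{itemize}[leftmargin=20pt]
\item The \emph{wall} of $(I,e)$ is $[z-\ell_j^{2/3},z+\ell_j^{2/3}]\times I$.
\item If $z^-<z^+$ are the points selected for the two ends of a component, then $(z^-,z^+)\times I$ is a \emph{box} over $I$, with base $(z^-,z^+)$. The base contains all points of the component within distance $0.99r_j$ of $F$. Hence the boxes of successive levels are nested.
\item Let $I$ have level $j\ge1$, and let $\hat I\supset I$ have level $j-1$. Remove the closed bases of the boxes over $I$ from the bases of the boxes over $\hat I$. For each remaining open interval $O$, the set $O\times J_I$ is a \emph{side gate} over $I$.
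\item If $I$ has level $n$ and $O$ is the base of a box over $I$, then $O\times J_I$ is a \emph{central gate} over $I$.
\end{itemize}

Gates have disjoint interiors, and their lateral sides lie in walls. There are at most $CW\ell_j^{-2d/3}$ gates over an interval of level $j$. Numbering them from left to right, we index the gates $B$ by a set that does not depend on $\bz$. The base of a gate $B$ of level $j$ lies in an interval $V_B$ of length at most $4r_j$ that does not depend on $\bz$ either: a component of $F_{j-1}\setminus F$ or of $F_n$.

For every selection, all gates lie in the deterministic set
\[
Q=\bigcup_{j=1}^n\ \bigcup_{I\text{ of level }j}\Sigma_j\times J_I,
\]
where $\Sigma_j=\{0.99r_j\le\dist(\cdot,F)\le r_{j-1}\}$ for $j<n$, and $\Sigma_n=\{\dist(\cdot,F)\le r_{n-1}\}$.

\subsection{The coupling}
Apply Lemma \ref{l:patch}, with labels $0$, $1$ and the gate indices, to obtain:
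\begin{itemize}[leftmargin=20pt]
\item $\cl^0$ and $\cl^B$, from the constant patterns $0$ and $B$;
\item $\bar\cl$, from the pattern equal to $1$ on $Q$ and to $0$ elsewhere;
\item $\cl^\bz$, from the previous pattern changed to $B$ in the interior of each gate $B$ of $\bz$.
\end{itemize}
The $\cl^B$ are independent of each other and of $(\cl^0,\bar\cl)$. By Lemma \ref{l:patch}(c), the law of $(\cl^0,\cl^\bz)$ does not depend on $\bz$. Therefore, \emph{if $\bz$ is chosen as a function of $\cl^0$, then $\cl:=\cl^\bz$ is still a directed landscape.}

We now make this choice. Fix $(I,e)$ of level $j$. Use \emph{level-$j$ units}, in which time, space and height are measured in multiples of $\ell_j$, $\ell_j^{2/3}$ and $\ell_j^{1/3}$. Write $p=p_j$, $I=[s,s+1]$, $r=p^{21}$, $R=p^{27}$ and $x_*=e-r/100$. Put
\begin{equation}\label{A}
A^0(y)=\cl^0(x_*,s-R;y,s)+\cl^0(y,s;x_*,s+R).
\end{equation}
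Call a candidate $z$ \emph{good} if $A^0(z+p^{10})-A^0(z)\ge p^5$. Select the first good candidate, or the first candidate if none is good.

Consider the interval of length $R^{2/3}=p^{18}$ starting at $e-p^{12}$. There $A^0$ is a sum of two independent rescaled copies of $\ca_1|_{[0,1]}$, plus an affine function with slope at most $p^{-6}$ in absolute value. The $p^2$ intervals $[z,z+p^{10}]$ lie in this interval and do not overlap. By \ref{B2} and the independence of Brownian increments, the probability that no candidate is good is at most $Ce^{-p^2/C}$.

Next let $B$ be a gate over an interval $I$ of level $j$, and let $\cs_B$ be the sheet of $\cl^B$ across $J_I$. Apply Proposition \ref{p:sheet} with $M=p_j^{82}$, after scaling, independently for each $B$. Outside an event of probability $e^{-p_j^{41}}$, in the original units,
\begin{equation}\label{split}
\cs_B=\cs_B'+\kappa_B\zeta_B\ \text{ on }V_B^2,\qquad\text{with }\kappa_B\ge p_j^{-C}\ell_j^{1/3}\text{ deterministic}.
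\end{equation}
The $\zeta_B$ are independent copies of $\zeta$, and are independent of $\Xi=(\cl^0,\bar\cl,(\cs'_B)_B)$.

Let $\mathsf G$ be the event on which all of the following hold: every $(I,e)$ has a good candidate; \eqref{split} holds for every $B$; $\cl^0$ and $\cl$ are $S$-regular; and $\cl^B$ is $p_j$-regular for every gate $B$ of level $j$. There are at most $e^{3p_j}$ conditions at level $j$, each failing with probability at most $Ce^{-p_j^{3/2}/C}$. Hence
\begin{equation}\label{good}
\P(\mathsf G^c)\le e^{-S}.
\end{equation}

\subsection{Geodesics avoid the walls}

\begin{lemma}\label{l:avoid}
On $\mathsf G$, no $\cl$-geodesic of a pair in $\cu$ meets a wall.
\end{lemma}

\begin{proof}
Fix $(I,e)$, with selected point $z$, and use the units and notation of \eqref{A}. For pairs in $[e-r,e+r]\times[s-R,s+R]$, regularity gives, in both $\cl$ and $\cl^0$,
\begin{equation}\label{local}
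|\ck(u)|\le Cp^3\max(\tau,p^{-90})^{1/3}.
\end{equation}
The bounds $C\omega$ of Lemma \ref{l:straight} become at most $p^2\tau^{2/3}$ for $p^{-90}\le\tau\le2R$. Define $A$ as in \eqref{A}, with $\cl$ in place of $\cl^0$.

\smallskip\noindent\textbf{Step 1.} We show that $|A(y)-A^0(y)|\le C$ for $|y-e|\le2p^{12}$.

By Lemma \ref{l:straight}(a), the geodesics for $A(y)$ and $A^0(y)$ stay in $U=(e-r/50,e+r/50)$. On $U$ the distance to $F$ is between $0.98r$ and $1.02r$, so $U$ can meet $\Sigma_i$ only for $i\in\{j,j+1\}$. Over $U$, the patterns of $\cl$ and $\cl^0$ therefore agree outside the time intervals $[k/2,k/2+p^{-90}]$, $k\in\Z$.

Cut one of these geodesics at the ends of those intervals. The long pieces have equal lengths in the two landscapes, by Lemma \ref{l:patch}(a). For each of the $2R$ short pieces, the two passage values between its ends differ by at most $Cp^{-27}$, by \eqref{local}. Summing gives the claim in both directions. Since $z$ is good,
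\begin{equation}\label{rise}
A(z+p^{10})-A(z)\ge p^5-C.
\end{equation}

\noindent\textbf{Step 2.} Suppose that a geodesic $\gamma$ of a pair in $\cu$ meets the wall. By \ref{A2}, Lemma \ref{l:straight}(b) applies. So $|\gamma-z|\le2p^{20}$ on the part of $[s-R,s+R]$ where $\gamma$ is defined, and $\gamma$ does not visit $F$ at those times. In the original units this time interval lies in $[-R_0,L+R_0]$. By \ref{A1} it contains no endpoint of $\gamma$, so $\gamma$ is defined on all of it. Moreover $\gamma(s\pm R)\ge x_*$ and $|\gamma(s\pm1)-z|\le3p^2$.

Put
\[
\tilde A(y)=\cl(\gamma(s-R),s-R;y,s)+\cl(y,s;\gamma(s+R),s+R).
\]
By \eqref{local}, rerouting $\gamma$ through $(z,s)$ between the times $s\pm1$ costs at most $Cp^4$. Thus $\tilde A(z)\ge\max\tilde A-Cp^4$. By \eqref{quad},
\[
A(z+p^{10})-A(z)\le\tilde A(z+p^{10})-\tilde A(z)\le Cp^4,
\]
which contradicts \eqref{rise}.
\end{proof}

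\subsection{Proof of Proposition \ref{p:main}}
Call a path joining the endpoints of $u\in\cu$ \emph{legal} if it avoids all walls and, in case (II), stays in $[-2W,2W]$. No endpoint lies in the interior of a gate: side gates avoid $F$, and the interior of a central gate avoids the times $\ell_n\Z$. So a legal path that meets the interior of a gate crosses it from bottom to top.

Let $w=(w_B)$ be a real vector. Define the \emph{value} of a legal path as follows. Each crossing of a gate $B$, from $x'$ to $y'$, contributes $\cs_B'(x',y')+\kappa_Bw_B$. The remaining pieces contribute their $\bar\cl$-lengths. Let $\Psi_u(\Xi,w)$ be the supremum of the values of legal paths for $u$. It is universally measurable, being a supremum of a Borel function over a Borel set of paths.

\smallskip\noindent\textbf{Step 1.} On $\mathsf G$ we have $\cl(u)=\Psi_u(\Xi,(\zeta_B)_B)$ for all $u\in\cu$.

Cut a legal path at the endpoints of all the intervals $J_I$. A piece outside the gates keeps a positive distance from the gates present at that time. By Lemma \ref{l:patch}(a), its $\bar\cl$-length equals its $\cl$-length. Likewise, a path inside a gate $B$ has equal $\cl^B$-length and $\cl$-length.

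A geodesic for $u$ is legal, by Lemma \ref{l:avoid} and, in case (II), Lemma \ref{l:straight}(a). Each of its crossings has length at most $\cs_B(x',y')$. Hence $\cl(u)\le\Psi_u$.

Conversely, a legal path enters and leaves a gate $B$ of level $j$ at points $x',y'$ that are more than $\ell_j^{2/3}$ away from its lateral sides. By Lemma \ref{l:straight}(a), an $\cl^B$-geodesic between them stays within $p_j^{-58}\ell_j^{2/3}$ of its chord, and so inside the gate. Thus $\cs_B(x',y')$ is the $\cl$-length of a path between the same points. Hence $\Psi_u\le\cl(u)$.

\smallskip\noindent\textbf{Step 2.} For a gate $B$ over $I$, put $v_B=\Delta_If/\kappa_B$, where $\Delta_If$ is the increment of $f$ over $I$. We claim that for all $w$ and $\theta$,
\begin{equation}\label{cov}
\Psi_u(\Xi,w+\theta v)=\Psi_u(\Xi,w)+\theta(f(t)-f(s)),\qquad u=(x,s;y,t)\in\cu.
\end{equation}
It suffices to show that along any legal path, the numbers $\kappa_Bv_B$ of the gates crossed add up to $f(t)-f(s)$.

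If $I\cap[s,t]$ has positive length, then during this time the path is either inside one box over $I$ or outside all of them. In the second case it has no endpoint in $I$, so $I\subset[s,t]$. We show by downward induction on the level that, in the first case, the gates crossed during $I$ contribute $\Delta_{I\cap[s,t]}f$.

At level $n$ we have $I\subset[s,t]$, and the path crosses just one central gate. At a lower level, consider each half $I'$ of $I$ that overlaps $[s,t]$. If the path is inside a box over $I'$, use the induction hypothesis. Otherwise $I'\subset[s,t]$, and the only gate crossed during $I'$ is one side gate over $I'$, which contributes $\Delta_{I'}f$. This completes the induction.

In case (II) the path is always inside the boxes of level $0$, and we are done. In case (I) it may be outside the only such box. It then crosses no gate, and $f(t)-f(s)=f(1)-f(0)=0$. This proves \eqref{cov}.

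\smallskip\noindent\textbf{Step 3.} The sum of $(\Delta_If)^2$ over the intervals of level $j$ is at most $\ell_j\|f'\|_2^2$. Since $d<1/2$,
\[
|v|^2\le CW\|f'\|_2^2\sum_{j\ge1}p_j^C\ell_j^{(1-2d)/3}\le S^CW\|f'\|_2^2 .
\]
Let $g(\theta)=\P(\Psi(\Xi,(\zeta_B)_B+\theta v)\in E)$. Step 1, \eqref{cov} and \eqref{good} give $|G(\theta)-g(\theta)|\le e^{-S}$ for every $\theta$. Now \eqref{first} and \eqref{second} follow from Lemma \ref{l:A1}. \qed

\section{Proof of main results}\label{s:proofs}

Call a nonempty compact set \emph{thin} if its upper box dimension is less than $1/2$. We drop the superscript from $\mu^F$. For any law $\lambda$ of a field, $\lambda_f$ is its image under adding $f(t)$.

\subsection{The stationary process: Proof of Theorem \ref{t:ibp}}\label{s:stat}
Start the KPZ fixed point from $\B$ at time $-T$, and observe it on $F$ modulo one global additive constant. By \ref{B1}, these laws are consistent as $T\to\infty$. They define a law $\nu$ on $C(F\times\R)$ modulo constants, invariant under time shifts. For $F=\{0\}$ this is the law of $X$, and it is also invariant under $X\mapsto c^{-1/3}X(c\,\cdot)$.

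A \emph{cylinder function} is a $C_b^1$ function of finitely many differences of values of the field. We write $\partial_f\Phi$ for its derivative in the direction $f$.

\begin{lemma}\label{l:score}
Let $F$ be thin, and let $f\in H^1(\R)$ be supported in a bounded interval $H$. There is a unique $\rho_f\in L^2(\nu)$ with $\int\partial_f\Phi\,d\nu=\int\Phi\rho_f\,d\nu$ for all cylinder functions $\Phi$. It satisfies
\begin{equation}\label{tv}
\|\nu_f-\nu\|\le\|\rho_f\|_{L^2(\nu)}\le C(F,|H|)\,\|f'\|_2.
\end{equation}
\end{lemma}

\begin{proof}
Uniqueness is clear, and the defining identity is linear in $f$. Using time shifts and a partition of unity, we may assume $H=[0,1]$ and $\|f'\|_2=1$.

Fix a large $S$ and finitely many points $(x_i,t_i)$ with $x_i\in F$ and $t_i$ dyadic. The maximizer of $\B(y)+\cl(y,-T;x_i,t_i)$ is of order $T^{2/3}$. So with probability tending to $1$ as $T\to\infty$, each supremum can be restricted to rational $y$ with $|y-x_i|\le\omega_S(T+t_i)$. Condition on $\B$ and apply Proposition \ref{p:main}, case (I), to these pairs, with $d$ and $W$ depending only on $F$. Average over $\B$, using Minkowski's inequality for \eqref{first}, and let $T\to\infty$. We obtain \eqref{first} and \eqref{second} for $G(\theta)=\nu_{\theta f}(E)$, first for cylinder sets and then for all Borel sets $E$.

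Take $S=\lceil16\log(1/\theta)\rceil$ for small $\theta$. This gives, for all $\theta\in(0,1]$,
\begin{equation}\label{holder}
|G(\theta)^{1/8}-G(0)^{1/8}|\le C\theta^{7/8},\qquad|G(2\theta)-2G(\theta)+G(0)|\le C\theta^{7/4}.
\end{equation}
Put $\sigma_\theta=(\nu_{\theta f}-\nu)/\theta$ for $\theta=2^{-k}$. The second bound gives $\|\sigma_{2\theta}-\sigma_\theta\|\le C\theta^{3/4}$. So $\sigma_\theta$ converges to a signed measure $\sigma$, and $\|\sigma-\sigma_\theta\|\le C\theta^{3/4}$. If $\theta\ge\nu(E)$, the first bound gives $|\sigma_\theta(E)|\le C\theta^{3/4}$. Hence
\[
|\sigma(E)|\le C\nu(E)^{3/4}\quad\text{for every }E.
\]
It follows that $\sigma$ has a density $\rho_f$ with $\nu(|\rho_f|>m)\le Cm^{-4}$. In particular $\|\rho_f\|_2\le C$. Letting $\theta\to0$ in $\int\Phi\,d\sigma_\theta$ gives the defining identity. Finally,
\[
\int\Phi\,d(\nu_f-\nu)=\int_0^1\!\!\int\Phi(\cdot+\theta f)\,\rho_f\,d\nu\,d\theta,
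\]
which gives the first inequality in \eqref{tv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ibp}]
Take $F=\{0\}$. The form $\mathcal J(f,g)=\E\rho_f\rho_g$ on $C_c^\infty(\R)$ is bilinear, nonnegative and continuous. By uniqueness of $\rho_f$, it inherits the symmetries of $\nu$.

Since it is translation invariant, the Bochner--Schwartz theorem \cite[Chapter II, \S3]{GV} gives a unique even positive tempered measure $m$ with $\mathcal J(f,f)=\int|\hat f|^2dm$. Invariance under $f\mapsto c^{-1/3}f(c\,\cdot)$ gives $m(cE)=c^{8/3}m(E)$. Hence $m(d\xi)=\mathfrak c|\xi|^{5/3}d\xi$ with $\mathfrak c<\infty$. If $\mathfrak c$ were $0$, then by \eqref{tv} the law of $X(1)$ would be translation invariant, which is impossible.

The space $C_c^\infty$ is dense in $H^{5/6}(\R)$, and convergence in $H^{5/6}$ implies uniform convergence. So $f\mapsto\rho_f$ and both identities extend by continuity. The first inequality in \eqref{tv} then holds for $f\in H^{5/6}(\R)$, with the same proof.
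\end{proof}

\subsection{Passing to general initial data}
Fix $x_0\in F$. Restrict the stationary field to $F\times[a,b]$, and fix its additive constant so that its value at $(x_0,a)$ is an independent standard normal variable. Call the resulting law $\nu^*$.

\begin{lemma}\label{l:ac}
For every $F$ and every $\h_0$, we have $\mu\ll\nu^*$.
\end{lemma}

\begin{proof}
We may assume that $\h_0$ is deterministic. We first work modulo constants. For $M\le\infty$ and $(x,t)\in F\times[a,b]$, put
\[
T_Mg(x,t)=\sup_{|y|\le M}\{g(y)+\cl(y,a/2;x,t)\}.
\]
Let $E_0$ be a $\nu^*$-null set that is invariant under adding constants, and let $\psi(y)=\min((|y|-M)_+,1)$. Take $\B$ independent of $\cl$. By the classical Cameron--Martin theorem, almost surely $T_\infty(\B-k\psi)\notin E_0$ for all integers $k$. On the event $\{T_{M+1}\B=T_M\B\}$, we have $T_\infty(\B-k\psi)=T_M\B$ for large $k$. Therefore $\P(T_{M+1}\B=T_M\B\in E_0)=0$.

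By \ref{B3}, the same holds with $\h_{a/2}$ in place of $\B$. By \eqref{growth} and \eqref{reg}, almost surely $T_M\h_{a/2}=\h$ for all large $M$. Hence $\mu(E_0)=0$.

Now let $\nu^*(E)=0$. Let $E_0$ be the set of fields $g$ for which $\{c:g+c\in E\}$ has positive Lebesgue measure. By Fubini's theorem $\nu^*(E_0)=0$, so $\mu(E_0)=0$. Apply Proposition \ref{p:sheet} to $\cl(\cdot,0;\cdot,a/2)$ on a large window. With probability arbitrarily close to $1$, it gives $\h=Y+\kappa\zeta$ on $F\times[a,b]$, where $\kappa>0$ and $\zeta$ is independent of the field $Y$. Since $\P(Y\notin E_0,\ Y+\kappa\zeta\in E)=0$, we conclude that $\mu(E)=0$.
\end{proof}

\begin{lemma}\label{l:cont}
If $F$ is thin, then $\|\mu_f-\mu\|\to0$ as $f\to0$ in $H^1[a,b]$. If $F=\{0\}$, the same holds as $f\to0$ in $H^{5/6}[a,b]$.
\end{lemma}

\begin{proof}
Extend $f$ to a function of comparable norm supported in $[a-1,b+1]$. Section \ref{s:stat} gives the claim for $\nu^*$ in place of $\mu$. Since also $\|f\|_\infty\to0$, it holds for $\psi\nu^*$ whenever $\psi$ is bounded and Lipschitz. Such $\psi$ are dense in $L^1(\nu^*)$, so Lemma \ref{l:ac} finishes the proof.
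\end{proof}

\subsection{Equivalence in Theorems \ref{t:one} and \ref{t:many}}

\begin{proposition}\label{p:lip}
Let $F$ be thin, and let $f$ be Lipschitz on $[0,b]$ with $f(0)=0$. Then $\mu_f\ll\mu$.
\end{proposition}

This proves the equivalence statements in both theorems. Indeed, restrictions of such functions are dense in $H^1[a,b]$ and in $H^{5/6}[a,b]$, and $\|\mu_f-\mu_g\|=\|\mu_{f-g}-\mu\|$. So Lemma \ref{l:cont} extends $\mu_f\ll\mu$ to all $f$ in the relevant space. Shifting $\mu_{-f}\ll\mu$ by $f$ gives $\mu\ll\mu_f$.

\begin{proof}
We may assume that $\h_0$ is deterministic. Constants may depend on $\h_0,F,f,a,b$. Divide $[0,b]$ into $N$ slabs of duration $\Delta=b/N$, and put $\lambda=\lceil\log N\rceil$. Let $\mathsf G_i$ be the event that \eqref{reg} holds, with $S=\lambda$, for all pairs in slab $i$. It depends only on that slab, and $\P(\mathsf G_i^c)=o(1/N)$.

\smallskip\noindent\textbf{Step 1.} Let $\gamma$ be a maximizing geodesic for $\h_t(x)$, where $(x,t)\in F\times[a,b]$. We claim that on $\bigcap_i\mathsf G_i$, for large $N$,
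\begin{equation}\label{loc}
M:=\max|\gamma|\le\lambda^2N^{1/3},\qquad|\gamma(s)-\gamma(s')|\le\lambda^3\Delta^{2/3}\ \text{ for }|s-s'|\le\Delta.
\end{equation}
Let $u$ be a pair of points on $\gamma$. Cutting $\gamma$ at the slab boundaries bounds $\ck(u)$ from above, and cutting the chord bounds it from below. This gives
\begin{equation}\label{crude}
|\ck(u)|\le C(\tau+\Delta)N^{2/3}\lambda\log^2(N+M).
\end{equation}
A chord from a fixed point where $\h_0$ is finite similarly gives $\h_t(x)\ge-CN^{2/3}\lambda^3$. By \eqref{growth}, $\h_0(y)\le C+y^2/b'$ for some $b'>b$. Splitting $\gamma$ where $|\gamma|=M$, we get
\[
\h_t(x)\le C+M^2/b'-(M-|x|)^2/b+CN^{2/3}\lambda\log^2(N+M).
\]
Hence $M\le CN^{1/3}\lambda^{3/2}$.

Now argue as in Lemma \ref{l:straight}, using \eqref{crude}. On an interval of length $\tau\ge\Delta$, the geodesic stays within $C\tau N^{1/3}\lambda^{3/2}$ of its chord. The chord over $[0,t]$ has slope at most $CM$, and $O(\lambda)$ halvings lead to any interval of length $\Delta$. So the oscillation of $\gamma$ on such an interval is at most $C\Delta N^{1/3}\lambda^{5/2}$. This proves \eqref{loc}.

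\smallskip\noindent\textbf{Step 2.} Let $\cu_i$ be the set of pairs $(y,s;x,t)$ in slab $i$ such that
\begin{itemize}[leftmargin=20pt]
\item $s$ is the initial time of the slab, and either $t$ is its final time or $x\in F$;
\item $|x|,|y|\le\lambda^2N^{1/3}$ and $|x-y|\le\lambda^3\Delta^{2/3}$.
\end{itemize}
The restrictions $Y_i=\cl|_{\cu_i}$ are independent. Let $\Phi(Y_1,\dots,Y_N)$ be the field obtained by maximizing $\h_0$ plus the passage values, over chains of such pairs in consecutive slabs. By Step 1, $\h=\Phi(Y_1,\dots,Y_N)$ on $\bigcap_i\mathsf G_i$.

Take $S=\lambda^3$, $R_0=S^{27}$ and $L=\lambda R_0$. Translate and rescale slab $i$ to $[-2R_0,L+2R_0]$, and call the part that corresponds to $[0,L]$ its \emph{core}. Define $f_N$ by $f_N(0)=0$, with $f_N'=f'$ on the cores and $f_N'=0$ elsewhere. The cores fill a fraction $\lambda/(\lambda+4)$ of the time, so $f_N\to f$ in $H^1$. Put $Y_i'(y,s;x,t)=Y_i(y,s;x,t)+f_N(t)-f_N(s)$. Then
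\[
\Phi(Y_1',\dots,Y_N')=\Phi(Y_1,\dots,Y_N)+f_N.
\]

We apply Proposition \ref{p:main}, case (II), to a countable dense subset of $\cu_i$ with dyadic times. In the rescaled slab, positions are bounded by some $W$ with $N\le W\le N\lambda^C$, and the rescaled set $F$ satisfies the covering assumption. Condition \ref{A2} holds because
\[
|x-y|\le\lambda^3((\lambda+4)R_0)^{2/3}\le\omega_S(2R_0).
\]
The derivative of the rescaled $f_N$ has $L^2$ norm at most $N^{-2/3}\lambda^C$. Thus $D\le N^{-1/6}\lambda^C$, and $D^8=o(1/N)$. By \eqref{first}, uniformly in $i$ and $E$,
\[
\P(Y_i'\in E)\le C\,\P(Y_i\in E,\ \mathsf G_i)+o(1/N).
\]

\noindent\textbf{Step 3.} By the last bound, the law of $Y_i'$ is absolutely continuous with respect to $\P(Y_i\in\cdot\,,\mathsf G_i)$, apart from a piece of mass $o(1/N)$. By independence, the law of $(Y_i')_i$ is absolutely continuous with respect to $\P((Y_i)_i\in\cdot\,,\bigcap_i\mathsf G_i)$, apart from a piece of mass $o(1)$.

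Let $\mu(E)=0$. Then $\Phi^{-1}(E)$ is null for the latter measure, so
\[
\mu_{f_N}(E)\le\P\big(\Phi(Y_1',\dots,Y_N')\in E\big)+\sum_i\P(\mathsf G_i^c)=o(1).
\]
By Lemma \ref{l:cont}, $\mu_f(E)=\lim_N\mu_{f_N}(E)=0$.
\end{proof}

\subsection{Singularity in Theorems \ref{t:one} and \ref{t:many}}

\subsubsection{One site}
Let $F=\{0\}$ and $f\notin H^{5/6}[a,b]$. By stationarity and scaling, $\E(X(t)-X(s))^2=\E X(1)^2\,|t-s|^{2/3}$, which is finite. So for smooth compactly supported $\phi$ with $\int\phi=0$,
\[
\E\Big(\int\phi X\Big)^2=-\tfrac12\E X(1)^2\iint\phi(s)\phi(t)|t-s|^{2/3}\,ds\,dt=C\int|\xi|^{-5/3}|\hat\phi(\xi)|^2d\xi .
\]
By Lemma \ref{l:A2}, there are such functions $\phi_k$, supported in $(a,b)$, with $\int\phi_kf=1$ and $\E(\int\phi_kX)^2\le2^{-k}$. The set $\{g:\int\phi_kg\to0\}$ has full $\nu^*$-measure, and so full $\mu$-measure by Lemma \ref{l:ac}. Under $\mu_f$ these integrals tend to $1$. This completes the proof of Theorem \ref{t:one}. \qed

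\subsubsection{An interval of sites}
Let $V$ be a nondegenerate compact interval in the interior of $F$. Choose $a'<b'$ in $[a,b]$ with $f(a')\ne f(b')$. Put $\Delta=(b'-a')/N$, $t_i=a'+i\Delta$ and $\eta=\Delta^{1/2}$. For $g\in C(F)$, $x\in V$ and large $N$, let
\[
T_ig(x)=\max_{|y-x|\le\eta}\{g(y)+\cl(y,t_i;x,t_{i+1})\},\qquad m_g(x)=\E\,T_ig(x).
\]
For $w\in C(F\times[a,b])$ define
\[
Z_N(w)=\sum_{i=0}^{N-1}\int_V\big(w(x,t_{i+1})-m_{w(\cdot,t_i)}(x)\big)\,dx .
\]
Since $m_{g+c}=m_g+c$, we have $Z_N(w+f)=Z_N(w)+|V|(f(b')-f(a'))$. So it suffices to show that $Z_N(\h)\to0$ in probability.

By Lemma \ref{l:straight}(b), with a large random $S$, all maximizing geodesics to $F\times[a,b]$ have a common modulus of continuity $C\omega_S$. Hence, with probability tending to $1$, $\h_{t_{i+1}}=T_i\h_{t_i}$ on $V$ for all $i$. After this substitution, $Z_N(\h)$ is a sum of martingale differences. We bound $\operatorname{Var}\int_VT_ig$ uniformly in $g$.

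By \eqref{reg}, $T_ig(x)$ differs from a deterministic number by at most $C\Delta^{1/3}\log^2N$ in $L^4$. Suppose that $|x-x'|>4\eta$. Apply Lemma \ref{l:patch} to a pattern that changes label at $(x+x')/2$, and to the two constant patterns. If all three landscapes are $(\log N)$-regular, then by Lemma \ref{l:straight}(a) the variables $T_ig(x)$ and $T_ig(x')$ equal their counterparts in the two independent landscapes. So their covariance is $O(N^{-5})$. Therefore
\[
\operatorname{Var}\int_VT_ig\le C\eta\Delta^{2/3}\log^4N .
\]
The martingale has variance at most $CN^{-1/6}\log^4N$, which tends to $0$. This completes the proof of Theorem \ref{t:many}. \qed

\subsection{Proof of Corollary \ref{cor}}
(a) Take a countable subset of $C_c^\infty(a',b')$ that is dense for the uniform norm. Shifts by its elements fix the path outside $(a',b')$. So by Theorem \ref{t:one}, almost every conditional law is quasi-invariant under all of them. Its support is a nonempty closed set invariant under these shifts, and is therefore full.

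(b) Constant shifts show that the law of the maximum is quasi-invariant under all translations. Hence it is equivalent to Lebesgue measure. The same holds for the difference of the maxima over two disjoint closed intervals, by shifting with multiples of a smooth function that equals $1$ on one and $0$ on the other. So this difference is almost surely nonzero. Countably many pairs of intervals give uniqueness. \qed

\appendix
\section{Technical lemmas}\label{app}

\begin{lemma}\label{l:A1}
Let $\zeta_1,\dots,\zeta_k$ be independent copies of $\zeta$, independent of $\Xi$. For $v\in\R^k$ and a measurable set $E$, put $g(\theta)=\P((\Xi,(\zeta_i)_i+\theta v)\in E)$. Then
\[
|g(\theta)^{1/8}-g(0)^{1/8}|\le C|v||\theta|,\qquad|g''|\le C|v|^2,
\]
with $C$ absolute.
\end{lemma}

\begin{proof}
The density $\varphi$ of $\zeta$ is $C^8$, is positive on $(0,10)$, and vanishes to order nine at both ends. So $\alpha_i=(\varphi'/\varphi)(\zeta_i)$ has mean zero and a finite eighth moment, and $\beta_i=(\varphi''/\varphi)(\zeta_i)$ is integrable. Write $\chi$ for the indicator of the event defining $g(\theta)$. Differentiating the product density gives
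\[
g'(\theta)=-\E\Big[\chi\sum_iv_i\alpha_i\Big],\qquad
g''(\theta)=\E\Big[\chi\Big(\big(\textstyle\sum_iv_i\alpha_i\big)^2+\sum_iv_i^2(\beta_i-\alpha_i^2)\Big)\Big].
\]
By the Marcinkiewicz--Zygmund inequality, $\|\sum_iv_i\alpha_i\|_8\le C|v|$. Hence $|g''|\le C|v|^2$, and H\"older's inequality gives $|g'|\le C|v|g^{7/8}$.
\end{proof}

\begin{lemma}\label{l:A2}
Let $f\in C[a,b]$. Suppose that $|\int\phi f|^2\le C\int|\xi|^{-5/3}|\hat\phi|^2d\xi$ for all $\phi\in C_c^\infty(a,b)$ with $\int\phi=0$. Then $f\in H^{5/6}[a,b]$.
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(\R)$ equal $1$ on $[a,b]$. For such $\phi$ and $|\xi|\le1$,
\[
|\hat\phi(\xi)|=\Big|\int\phi(t)\chi(t)(e^{-i\xi t}-1)\,dt\Big|\le C|\xi|\,\|\phi\|_{H^{-5/6}}.
\]
Hence $|\int\phi f|\le C\|\phi\|_{H^{-5/6}}$. By the Hahn--Banach theorem there is $g\in H^{5/6}(\R)$ with $\int\phi(f-g)=0$ for all such $\phi$. Then $f-g$ is constant on $[a,b]$.
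\end{proof}

\end{document}
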